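# The stationary Boltzmann equation from hard-sphere dynamics under gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider hard spheres in a bounded domain under gravity. Boundary reservoirs, which may have very different temperatures, inject and absorb particles. The dynamics inside the domain is deterministic. For a large but fixed mean free path, we prove that the stationary state of the particle system converges, in the Boltzmann–Grad limit, to a solution of the stationary nonlinear Boltzmann equation. More generally, Lanford's theorem holds uniformly on the time interval $[0,\infty]$. We also prove a central limit theorem in the nonequilibrium steady state.

## 1. Introduction

### 1.1 The problem and previous results

A dilute gas driven by reservoirs is expected to reach a steady state described by the stationary Boltzmann equation. To derive this from mechanics, one must let time go to infinity *before* the particle diameter $\varepsilon$ goes to zero. The best previous results known to me are the following.

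- **Finite times.** Lanford [L] derived the Boltzmann equation for short times. Deng, Hani and Ma [DHM] reached any time up to which the Boltzmann solution stays regular; see [DJW, O1] for potentials. The time is fixed or diverges very slowly as $\varepsilon\to0$.
- **All times.** Illner and Pulvirenti [IP] treated a small cloud dispersing into vacuum, where there is no nontrivial steady state.
- **Boundaries.** Dolmaire [D] and Le Bihan [LB] obtained short-time derivations. The stationary problem is a stated motivation in [LB].
- **Steady states.** Caprino and Pulvirenti [CP], and Caprino, Pulvirenti and Wagner [CPW], solved the problem at large mean free path for models with *stochastic* collisions. The *linear* Lorentz gas is treated in [BNPP].
- **Fluctuations.** The covariance was found by Spohn [S]. Gaussian limits are known for short times [B1], at equilibrium [B2], and on finite regular time intervals [O2].

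To my knowledge, no nonequilibrium steady state of deterministic hard spheres has been shown to obey the Boltzmann equation. We prove such a result.

### 1.2 The model

Let $d\ge2$ and $g>0$. Let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain whose boundary is $C^1$ outside a closed set of zero area, for example a ball or a box. Write $z=(x,v)$, let $\mathbf n$ be the outward normal, and put $\Sigma_\pm=\{x\in\partial\Omega,\ \pm v\cdot\mathbf n>0\}$. The diameter is $\varepsilon\le1$, and $\mu=\varepsilon^{1-d}$.

- Between events, $\dot x=v$ and $\dot v=-ge_d$.
- Particles $(x,v)$ and $(x+\varepsilon\omega,v_*)$ with $b:=((v-v_*)\cdot\omega)_+>0$ collide elastically: $v'=v-b\omega$ and $v_*'=v_*+b\omega$.
- A particle is removed when its centre reaches $\partial\Omega$.
- Injections are attempted at the points of a Poisson process on $\mathbb R\times\Sigma_-$ of intensity $\mu G(z)|v\cdot\mathbf n|\,dt\,d\sigma\,dv$. An attempt is rejected if it would create an overlap.

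The inflow $G$ and the initial density $f_0$ are continuous almost everywhere and satisfy, for some $a,\beta>0$,
$$0\le G,\ f_0\le a\,e^{-\beta|v|^2}.\tag{1}$$

Put $D=v\cdot\nabla_x-g\partial_{v_d}$, and write $\int_*$ for integration against $b\,d\omega\,dv_*$. The Boltzmann equation is
$$(\partial_t+D)f=\int_*(f'f_*'-ff_*),\qquad f=G\ \text{ on }\Sigma_-.\tag{2}$$
A *mild* solution satisfies the equation integrated along characteristics.

### 1.3 Results

Call a law on finite configurations *regular* if it is absolutely continuous for each particle number.

**Proposition 1.** *For all $a$ and $\varepsilon$, the dynamics started from a regular law is almost surely well defined. There is a unique regular stationary law $P_\varepsilon$, and every regular law converges to it in total variation.*

Start the gas from the Poisson law of intensity $\mu f_0$, conditioned on no overlap. Let $P_{\varepsilon,T}$ be its law after time $T$, and set $P_{\varepsilon,\infty}=P_\varepsilon$. The correlation functions are defined by
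$$\int\psi\,f_k^{\varepsilon,T}=\mu^{-k}\,E_{\varepsilon,T}\sum_{i_1,\dots,i_k\text{ distinct}}\psi(z_{i_1},\dots,z_{i_k}).$$
The weights $M$ and $m$ below are given explicitly in (5); $M$ is a local Maxwellian.

**Theorem 2.** *There is $a_0=a_0(d,\Omega,g,\beta)>0$ such that the following holds for $a\le a_0$. In the class $|f|\le M$, equation (2) has a unique global mild solution $f(t)$ with $f(0)=f_0$, and a unique stationary mild solution $f(\infty)$. For every $k$,*
$$\lim_{\varepsilon\to0}\ \sup_{0\le T\le\infty}\big\|f_k^{\varepsilon,T}-f(T)^{\otimes k}\big\|_{L^1}=0.\tag{3}$$
*Moreover, uniformly in $\varepsilon$ and $T$,*
$$\|f_1^{\varepsilon,T}-f_1^{\varepsilon,\infty}\|_{L^1}\le Ce^{-T},\qquad \|f_k^{\varepsilon,T}-(f_1^{\varepsilon,T})^{\otimes k}\|_{L^1}\le C_k\,\varepsilon^{d-1}.\tag{4}$$

The case $T=\infty$ of (3) is the derivation of the stationary equation. In particular, the limits $T\to\infty$ and $\varepsilon\to0$ commute.

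**Theorem 3.** *Let $a\le a_0$ and $f=f(\infty)$. Let $\varphi$ be real and continuous with $|\varphi|\le1$, and put $\pi=\mu^{-1}\sum_i\varphi(z_i)$. Then*
$$P_\varepsilon(|\pi-E_\varepsilon\pi|>\delta)\le2e^{-c\mu\delta^2}\qquad(0<\delta\le1).$$
*Under $P_\varepsilon$, the variable $\sqrt\mu\,(\pi-E_\varepsilon\pi)$ converges in law to a centred Gaussian of variance*
$$V(\varphi)=\int\varphi^2f\,dz+\int_{-\infty}^0dt\int dz\int_*(f'f_*'-ff_*)\,\chi\chi_*.$$
*Here $\chi$ is the unique mild solution on $t\le0$, with $\chi/m$ bounded, of*
$$-(\partial_t+D)\chi=\int_*f_*(\chi'+\chi_*'-\chi-\chi_*),\qquad \chi|_{\Sigma_+}=0,\quad\chi(0)=\varphi.$$

The second term in $V$ is Spohn's nonequilibrium correction.

**Scope.** No closeness to equilibrium is assumed, and $a$ does not depend on $\varepsilon$. The condition $a\le a_0$ is a large mean free path assumption, as in [CP, CPW]. Any $g>0$ is allowed. The proof does not cover $g=0$, arbitrary mean free path, or diffusely reflecting walls.

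### 1.4 The idea

Kim [K] proved stability of Vlasov–Poisson steady states with inflow by the following mechanism. Gravity bounds the time a particle spends in the domain in terms of its energy. Gaussian weights in the energy then make Duhamel integrals small uniformly in time.

For hard spheres, the exit-time bound fails for individual particles, because collisions can keep a particle aloft. We recover it for arbitrary *groups* of particles by combining gravity with the monotonicity of the virial, as used in [IP]. This gives two weights, one for each direction of time, that are monotone through any number of recollisions.

Exploring a collision cluster alternately backward and forward with these weights gives a bound independent of the time span (Lemma 4). We insert this bound into a cluster expansion on real trajectories, a method introduced for short times in [B3].

Constants $C,c$ depend only on $d,\Omega,g,\beta$.

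## 2. The escape weights

Choose $R$ with $\overline\Omega\subset\{|x|<R\}$, and set
$$w=1+\tfrac{\beta}{24}|v|^2,\qquad H=\tfrac12|v|^2+g(x_d+R),\qquad q=\kappa\,(x-2Re_d)\cdot v.$$
Then $DH=0$. Since $g>0$, we can fix $\kappa$ so large that
$$Dq=\kappa\big(|v|^2+g(2R-x_d)\big)\ge\kappa(|v|^2+gR)\ge4w.$$
A collision conserves $\sum H$ and increases $\sum q$ by $\kappa\varepsilon b\ge0$. Define
$$M=aKe^{-3\beta H/2+q},\qquad m=Ke^{\beta H/2-q}.\tag{5}$$
Since $|q|\le C|v|$, we can fix $K$ large, independently of $a$, so that the following hold on $\overline\Omega\times\mathbb R^d$.

**(W1)** $e^{3w}\,a\,e^{-\beta|v|^2}\le M$, and $w\le\log m\le Cw$.

**(W2)** $DM\ge4wM$ and $Dm\le-4wm$. At a collision, forward in time, $\prod M$ does not decrease and $\prod m$ does not increase. For a collision at a single point, $M'M_*'=MM_*$ and $m'm_*'=mm_*$.

**(W3)** $Mm\le aK^2e^{-\beta|v|^2/2}$. Extend $Mm$ by zero outside $\overline\Omega$. For $a\le a_0$ with $a_0$ small, and every $\varepsilon\in[0,1]$, it follows that
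$$\int_*(Mm)(x\pm\varepsilon\omega,v_*)\le Ca\,w(v)\le\tfrac18w(v).$$

For a configuration $Z$, put $\mathcal L(Z)=\sum_i\log m(z_i)$. In the absence of injections, $\mathcal L$ jumps only downward, and between jumps
$$\frac{d\mathcal L}{dt}\le-4\sum_iw(v_i)\le-c\,\mathcal L.\tag{6}$$
Thus $\int_0^\infty\sum_iw(v_i)\,dt\le\mathcal L(Z)/4$, whatever collisions occur. This is the many-particle form of Kim's exit-time bound.

## 3. Proof of Proposition 1

**Parabolas.** Free trajectories form a space $\mathcal P\cong\mathbb R^{2d}$ with Liouville measure $d\ell$. If a parabola is described by a point at which it crosses a space-time surface $S$, then $d\ell$ becomes the flux measure $d\nu$. We use three kinds of surface:
$$d\nu=\begin{cases}dx\,dv,&S=\{t\}\times\Omega,\\ |v\cdot\mathbf n|\,dt\,d\sigma\,dv,&S=\mathbb R\times\partial\Omega,\\ \varepsilon^{d-1}|(v-\dot y)\cdot\omega|\,dt\,d\omega\,dv,&S=\{x=y(t)+\varepsilon\omega\},\ y\in\mathcal P.\end{cases}\tag{7}$$

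On pairs of parabolas that come closer than $\varepsilon$, let $\mathcal C$ be the map sending the incoming pair to the outgoing pair. It is a diffeomorphism. It preserves $d\ell\,d\ell_*$ by the last line of (7), because $(v,v_*)\mapsto(v',v_*')$ is orthogonal and preserves $|(v-v_*)\cdot\omega|$.

**Well-posedness.** Call a tuple of parabolas degenerate if it has a tangential contact, meets $\partial\Omega$ tangentially or at a singular point, has two simultaneous events, or has an event at an endpoint of the time interval considered. By (7) and Fubini's theorem, degenerate tuples form a null set.

Consider finitely many particles, keeping also the parabolas of those not yet injected or already removed. Up to the first degeneracy, the current tuple is obtained from the original one by finitely many applications of $\mathcal C$. There are countably many such compositions, so degeneracies occur only on a null set. The same argument shows that regular laws stay regular.

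Collisions cannot accumulate. Indeed, in the freely falling frame the motion between boundary events is ordinary hard-sphere motion in $\mathbb R^d$. For that motion, the number of binary collisions of $n$ identical balls is bounded in terms of $n$ [BFK]. From now on we discard degenerate configurations.

**The stationary law.** Realize the attempts $(t_p,z_p)$ on the whole time axis. With $c$ as in (6), put
$$\Theta(t)=\sum_{t_p\le t}e^{-c(t-t_p)}\log m(z_p).$$
This process is stationary and has finite mean. A long interval without attempts has positive probability, so $\mathbb P(\Theta(0)<1/2)>0$. By ergodicity of the Poisson process, almost surely $\Theta(t_*)<1/2$ for some integer $t_*\le0$.

Start the gas from $Z$ at time $-T$. By (6),
$$\mathcal L(t_*)\le e^{-c(t_*+T)}\mathcal L(Z)+\Theta(t_*)<1$$
for large $T$. A nonempty configuration has $\mathcal L\ge1$, so the gas is empty at time $t_*$.

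Hence the state at time $0$ is eventually independent of $T$ and $Z$. Its law $P_\varepsilon$ is the total variation limit of the evolution of every regular law. It is therefore regular, stationary and unique. ∎

## 4. A cluster bound uniform in time

From now on $a\le a_0$. Shift time so that the gas starts at $-T>-\infty$ and is observed at $0$.

A *birth* is either an initial particle or a boundary point at a time in $(-T,0)$. Births carry the measure
$$d\lambda=f_0\,dz+G\,|v\cdot\mathbf n|\,dt\,d\sigma\,dv.$$
We write $\widehat G$ for $f_0$ or $G$, according to the type of birth.

A finite set of births is *admissible* if, in the dynamics it generates, no particle is born overlapping another. It is a *cluster* if, in addition, all its particles are connected through collisions during $[-T,0]$. Clusters of $n$ particles carry the measure $W=\mu^n\lambda^{\otimes n}/n!$. The *size* of a cluster $\gamma$ is
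$$|\gamma|=\sum_{\text{births}}w(v)+\int_{-T}^0\sum_{i\text{ present}}w(v_i(t))\,dt.$$

**Lemma 4.** *Let $S$ be a surface in (7), restricted to $[-T,0]\times\overline\Omega$. Let $\gamma\cap S$ be the set of points $\xi=(t,z)$ at which a particle of $\gamma$ meets $S$. For every $\psi\ge0$,*
$$\int W(d\gamma)\,e^{3|\gamma|}\sum_{\xi\in\gamma\cap S}\psi(\xi)\le\mu\int\psi\,Mm\,d\nu.$$

**Proof.**

*Step 1: exploration.* A *flight* is a parabolic arc between consecutive events of one particle. View $\gamma$ as a directed graph whose edges are flights. The marked point $\xi$ cuts one flight, the *root flight*, into a backward leg and a forward leg. One of these may have length zero.

Let $A_0=\{\xi\}$. For odd $j$, obtain $A_j$ from $A_{j-1}$ by adding all collisions that precede one of its elements along a chain of flights. For even $j$, add those that follow one. Since $\gamma$ is connected, every collision lies in some $A_j$. We find $A_j\setminus A_{j-1}$ in the $j$th *sweep*.

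Initially the two legs at $\xi$ are *waiting*. In an odd sweep a clock runs from $0$ down to $-T$. Each waiting backward leg becomes an *active* particle when the clock reaches its starting point. Active particles are followed backward until their births.

Consider a collision $\alpha\in A_j\setminus A_{j-1}$ when the clock reaches it.

- Neither incoming flight has been seen before. Such a flight starts earlier than $\alpha$, and it cannot start in $A_{j-1}$. Indeed, $A_{j-1}$ is closed under successors for $j\ge3$, and for $j=1$ the point $\xi$ is later than $\alpha$.
- An outgoing flight that ends in $A_j$ is active: either its end was found in this sweep, or it was a waiting leg. An outgoing flight that does not end in $A_j$ has not been seen before. At least one outgoing flight is active.

If both outgoing flights are active, $\alpha$ is a *recollision*. It is determined by the backward dynamics of the active particles, and we record nothing.

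Otherwise $\alpha$ is a *creation*. We record the sweep, the index of the active particle $(x,v)$, the time $s$, and the parameters $(\omega,v_*)$ of the other outgoing state $z_*=(x-\varepsilon\omega,v_*)$. The flight of $z_*$, called the *partner flight*, becomes a waiting forward leg. In both cases the two incoming flights become active.

Even sweeps are the mirror image. The clock runs forward, and particles are followed until they exit or reach time $0$. At a creation, the partner is the incoming state $z_*=(x+\varepsilon\omega,v_*)$, and it becomes a waiting backward leg.

Each flight is traversed exactly once. The *record*, consisting of $\xi$ and the list of creations, determines $(\gamma,\xi)$.

*Step 2: change of variables.* We claim that, on the set of records that occur, the measure of marked clusters is
$$\mu\,d\nu(\xi)\prod_{\text{creations}}b\,ds\,d\omega\,dv_*\prod_{\text{births}}\widehat G.\tag{8}$$
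The computation is in the spirit of the cutting of collision graphs in [DHM].

Fix the combinatorial type of a marked cluster with $n$ particles. Treat the parabolas of all its flights as independent variables. For each collision put $r_\alpha=\mathrm{out}_\alpha-\mathcal C(\mathrm{in}_\alpha)$, so that actual clusters satisfy $r=0$. Consider the maps
$$\Psi_1=(\text{birth flights},\,r),\qquad\Psi_2=(\text{root and partner flights},\,r).$$

In chronological order, $d\Psi_1$ is block triangular with identity diagonal blocks. In the order of exploration, $d\Psi_2$ is block triangular by Step 1. The diagonal block of $r_\alpha$ is the identity in a forward sweep and $-d\mathcal C$ in a backward sweep. Counting variables shows that there are $n-1$ partners.

Both Jacobians have modulus one. The local map $\Psi_2\circ\Psi_1^{-1}$ fixes $r$, so its restriction to $r=0$ preserves volume. Now apply (7) to the root and then to each partner in turn. Since $\mu^n\varepsilon^{(d-1)(n-1)}=\mu$, and $1/n!$ removes the labels, we obtain (8).

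*Step 3: summation.* During the exploration, let $Y$ be the product of the following factors:

- $\exp(3\int w\,dt)$ over the arcs already traversed;
- $e^{3w}\widehat G$ for each birth already found;
- $M$ for each active or waiting backward leg, at its current point;
- $m$ for each active or waiting forward leg, at its current point.

Initially $Y=(Mm)(\xi)$. At the end $Y=e^{3|\gamma|}\prod\widehat G$.

From any state, continue the exploration without creations, stopping if a degeneracy occurs. Let $u\in[0,u_1]$ be the elapsed clock time, and let $\bar w(u)$ be the sum of $w$ over the active particles. By (W2),
$$dY/du\le-\bar w\,Y.$$
By (W1) and (W2), $Y$ does not increase at recollisions or when a leg ends. A creation multiplies $Y$ by at most $(Mm)(z_*)$.

Let $I_J$ be the integral of the final value of $Y$ over all valid continuations with at most $J$ further creations, and put $I_{-1}=0$. Suppose $I_{J-1}\le Y$ in every state. Splitting at the next creation and using (W3) gives
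$$I_J\le Y(u_1)+\tfrac18\int_0^{u_1}\bar w(u)Y(u)\,du\le Y(0).$$
So $I_J\le Y$ for all $J$. Let $J\to\infty$ and use (8). ∎

## 5. The cluster expansion

For complex $\varphi$ with $|\varphi|\le1$, put $\Phi=\sum_i\varphi(z_i(0))$. Let $N$ be the number of particles at time $0$. On a cluster, $|\Phi|\le N\le|\gamma|$.

### 5.1 Polymers

Sum out the rejected attempts in the Poisson law. The set $X$ of actual births then has law proportional to
$$\frac{\mu^n}{n!}\,\mathbf 1_{\{X\text{ admissible}\}}\,e^{-\mu\lambda(\mathrm{free}(X))}\,d\lambda^{\otimes n},$$
where $\mathrm{free}(X)$ is the set of boundary births that no particle of $X$ would block.

Expand the exponential in a power series, and call its integration points *ghosts*. A ghost is thus a boundary birth with signed measure $W=-\mu\lambda$. We give it size $1$ and $\Phi=N=0$. A *polymer* is a cluster or a ghost.

Two clusters are *incompatible*, written $\gamma\nsim\gamma'$, if under their separate evolutions they have particles within distance $\varepsilon$ at some time. A ghost is incompatible with every cluster that blocks it. Ghosts are mutually compatible.

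Admissible sets correspond exactly to families of pairwise compatible clusters. Hence $E_{\varepsilon,T}\,e^\Phi=\Xi(\varphi)/\Xi(0)$, where
$$\Xi(\varphi)=\sum_{k\ge0}\frac1{k!}\int\prod_{i<j}\big(1-\mathbf 1_{\gamma_i\nsim\gamma_j}\big)\prod_{j=1}^ke^{\Phi(\gamma_j)}W(d\gamma_j).\tag{9}$$

Call an incompatibility a *birth overlap* if it involves a ghost, or if it first occurs at the birth of one of the two particles concerned. Otherwise call it a *crossing*. Let $\theta_\varepsilon(\gamma)\le|\gamma|$ be the total time that the particles of $\gamma$ spend within distance $\varepsilon$ of $\partial\Omega$.

**Lemma 5.** *If $a_0$ is small enough, then for every polymer $\gamma$,*
$$\int\mathbf 1_{\gamma'\nsim\gamma}\,e^{3|\gamma'|}\,|W|(d\gamma')\le|\gamma|.$$
*Birth overlaps contribute at most $Ca\,(\varepsilon|\gamma|+\theta_\varepsilon(\gamma))$.*

**Proof.** At a crossing, a particle of $\gamma'$ enters the tube of radius $\varepsilon$ around a flight of $\gamma$. By Lemma 4, (W3) and $\mu\varepsilon^{d-1}=1$, crossings contribute at most $|\gamma|/8$.

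Suppose a birth of $\gamma$, or the ghost $\gamma$ itself, is overlapped by a particle of $\gamma'$. Lemma 4 on that time slice gives at most $Ca\mu\varepsilon^d=Ca\varepsilon$ for each birth. This includes overlaps at time $-T$.

In the remaining case, $\gamma'$ is a ghost, or has a boundary birth, within $\varepsilon$ of a particle of $\gamma$. A ball of radius $\varepsilon$ meets $\partial\Omega$ in area at most $C\varepsilon^{d-1}$. Lemma 4 on the boundary, and (1) for ghosts, give the bound $Ca\,\theta_\varepsilon(\gamma)$. ∎

Marking a birth in Lemma 4 also shows that $\int e^{3|\gamma|}\,d|W|<\infty$ for finite $T$.

### 5.2 Expansion of the logarithm

For $\Gamma=(\gamma_1,\dots,\gamma_k)$, let
$$U(\Gamma)=\frac1{k!}\sum(-1)^{\#\text{edges}},$$
where the sum runs over the connected spanning subgraphs of the incompatibility graph. We use the Kotecký–Preiss criterion in the following form.

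**Theorem** (Ueltschi [U, Theorem 1]). *Let $\eta$ be a complex measure on polymers, and let $A\ge0$ be a function with $\int e^A\,d|\eta|<\infty$. Suppose that $\int\mathbf 1_{\gamma'\nsim\gamma}\,e^{A(\gamma')}|\eta|(d\gamma')\le A(\gamma)$ for every $\gamma$. Then the partition function with polymer measure $\eta$, as in (9), equals $\exp\sum_{k\ge1}\int U\,d\eta^{\otimes k}$, with absolute convergence. Moreover, for every $\gamma_1$,*
$$1+\sum_{k\ge2}k\int|U(\Gamma)|\prod_{j=2}^k|\eta|(d\gamma_j)\le e^{A(\gamma_1)}.$$

By Lemma 5, this applies with $A(\gamma)=|\gamma|$, both to $\eta=e^\Phi W$ and to $\eta=e^{2|\gamma|}|W|$. Extend $\Phi$, $N$ and the size additively to $\Gamma$, and put $\mathcal W_T=U\prod_jW(d\gamma_j)$, summed over $k\ge1$. We obtain
$$\log E_{\varepsilon,T}\,e^\Phi=\int(e^{\Phi}-1)\,d\mathcal W_T,\tag{10}$$
$$\int N\,e^{2|\Gamma|}\,d|\mathcal W_T|\le\int N\,e^{3|\gamma|}\,d|W|\le C\mu.\tag{11}$$
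The last inequality is Lemma 4 at time $0$. The constant does not depend on $T$.

### 5.3 Infinite time and proof of (4)

Define $\mathcal W_\infty$ in the same way, using only boundary births in $(-\infty,0)$. It agrees with $\mathcal W_T$ on sequences whose births all occur after $-T$. By monotone convergence, it satisfies (11).

If $U(\Gamma)\ne0$, the lifetimes of the particles of $\Gamma$ cover an interval. So if $N(\Gamma)\ge1$ and some birth occurs at or before $-T$, then $|\Gamma|\ge T$. By (11),
$$\int N\,e^{|\Gamma|}\,d|\mathcal W_T-\mathcal W_\infty|\le C\mu\,e^{-T}.\tag{12}$$

Note that $|e^\Phi-1|\le Ne^{|\Gamma|}$. In particular, (10) and (11) give $\sup_TE_{\varepsilon,T}\,e^N\le e^{C\mu}$. Thus $e^\Phi$ is uniformly integrable when $\sup|\varphi|<1$. By Proposition 1 and (12), identity (10) then holds for $T=\infty$ as well.

Expand (10) in powers of $e^\varphi-1$. The $j$th factorial cumulant measure is
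$$c_j=\int\sum_{i_1,\dots,i_j\text{ distinct}}\delta_{(z_{i_1}(0),\dots,z_{i_j}(0))}\,d\mathcal W_T.$$
Its total variation is at most $C_j\mu$, by (11). The measure $\mu^kf_k^{\varepsilon,T}$ is the sum, over partitions of $\{1,\dots,k\}$, of the tensor products of these cumulants. The partition into singletons gives $(\mu f_1^{\varepsilon,T})^{\otimes k}$, and every other partition gives $O(\mu^{k-1})$.

This proves the second bound in (4). The first follows from (12) applied to $c_1$.

## 6. The Boltzmann–Grad limit

### 6.1 The limiting system

For $T\in[0,\infty]$, consider on $-T<t<0$ the system
$$(\partial_t+D)F=\int_*(F'F_*'-FF_*)B_*,\qquad-(\partial_t+D)B=\int_*(B'B_*'-BB_*)F_*.\tag{13}$$
The data are $F=G$ on $\Sigma_-$, $B=1$ on $\Sigma_+$, $B(0)=e^\varphi$, and $F(-T)=f_0$ if $T<\infty$. Systems of this type appear in [B1].

In the mild form, $F$ is integrated backward and $B$ forward along a parabola until the data are reached. This takes finite time even when $T=\infty$. By (W2), along an arc in $\Omega$,
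$$\int_{t_1}^{t_2}wM\,dt\le\tfrac14\big[M\big]_{t_1}^{t_2},\qquad\int_{t_1}^{t_2}wm\,dt\le-\tfrac14\big[m\big]_{t_1}^{t_2}.\tag{14}$$

Suppose $|F|\le M$ and $|B|\le m$. By (W2) and (W3), each of the two cubic terms in the first equation is bounded by $wM/8$, and each in the second by $wm/8$. By (W1), the data are bounded by $M$ and $m$.

Hence, by (14), the mild map preserves the bounds $|F|\le M$ and $|B|\le m$. This remains true when every term is replaced by its absolute value. On this set the map is a contraction, with constant $2\cdot3\cdot\frac18\cdot\frac14<1$, for the norm $\max(\|F/M\|_\infty,\|B/m\|_\infty)$.

So (13) has a unique solution in this set. Iteration expresses it as an absolutely convergent sum over finite ternary trees. A branch ends either at the data or at a vertex with parameters $(s,\omega,v_*)$. A *gain* vertex has weight $b$, and a *loss* vertex has weight $-b$.

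Since $1\le m$, the same contraction with $B\equiv1$ gives the unique solutions $f(t)$ and $f(\infty)$ of Theorem 2. For $\varphi=0$, uniqueness in (13) then gives $B\equiv1$ and $F(t)=f(T+t)$.

### 6.2 Convergence

Define the complex measure
$$\rho_\varphi^{\varepsilon,T}=\mu^{-1}\int e^{\Phi}\sum_i\delta_{z_i(0)}\,d\mathcal W_T.$$
For $\varphi=0$ it equals $f_1^{\varepsilon,T}dz$.

**Proposition 6.** *Let $\varphi$ be continuous with $|\varphi|\le1$. If $\varepsilon_j\to0$ and $T_j\to T\in[0,\infty]$, then $\rho_\varphi^{\varepsilon_j,T_j}\to e^\varphi F(0)\,dz$ in total variation.*

**Proof.**

*Step 1: truncation.* By (11), sequences with $|\Gamma|>L$ contribute at most $Ce^{-L}$. Fix $L$ and restrict to $|\Gamma|\le L$. There are then at most $L$ polymers and at most $L$ particles. All times lie in $[-L,0]$, and all speeds are bounded by conservation of energy.

*Step 2: removal of birth overlaps.* By symmetry, put the marked particle in $\gamma_1$, at the cost of a factor $k$. Write
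$$kU(\Gamma)=\frac1{(k-1)!}\sum_\tau \widetilde U(\Gamma).$$
Here $\tau$ runs over the spanning trees of the incompatibility graph, and $\widetilde U$ is $k!\,U$ divided by their number. Then $|\widetilde U|\le C_L$, and $\widetilde U=(-1)^{k-1}$ when that graph is itself a tree.

Suppose an edge of $\tau$ is a birth overlap. At least one of its ends is a cluster $\gamma$. Integrate out all the other polymers, from the leaves of $\tau$ toward $\gamma$, using Lemma 5. The contribution is at most
$$C_L\,\mu^{-1}\int\big(\varepsilon+\theta_\varepsilon(\gamma)\big)\,W(d\gamma),$$
where the integral is over clusters living in $[-L,0]$.

By Lemma 4 marked at a birth, these clusters have mass at most $C_L\mu$. By Lemma 4 on time slices, the integral of $\theta_\varepsilon$ is at most $C_L\mu\varepsilon$. The contribution is therefore $O_L(\varepsilon)$. We may assume that all edges of $\tau$ are crossings, so that there are no ghosts.

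*Step 3: coordinates.* Root $\tau$ at $\gamma_1$. Explore $\gamma_1$ from its marked point $(0,z)$, as in Lemma 4. Explore every other cluster from its first contact with its parent.

Record that crossing by the parent particle $(x,v)$, the time $s$, and the state $(x+\varepsilon\omega,v_*)$ of the child particle. List the clusters by generation, then by parent, then by crossing time. This removes the labels and cancels $1/(k-1)!$.

By (7) and (8), the remaining part of $\rho_\varphi^{\varepsilon,T}$ is given by the integral over valid records of
$$\widetilde U\,e^\Phi\prod_{\text{births}}\widehat G\ \ dz\prod_{\text{creations and crossings}}b\,ds\,d\omega\,dv_*.\tag{15}$$
The records lie in finitely many bounded parameter sets, independent of $\varepsilon$. The integrand is bounded.

Now build trajectories from a record with $\varepsilon=0$, performing only the recorded collisions. Call the record *valid in the limit* if each vertex falls within the lifetime of the leg on which it is placed.

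Such records correspond exactly to the trees in the expansion of $e^{\varphi(z)}F(0,z)$. Creations are gain vertices and crossings are loss vertices. Conversely, cutting a tree at its loss vertices recovers the clusters, and the sweeps determine the order of the record. The sign of the tree is $(-1)^{k-1}$.

*Step 4: almost every tree has no extra contact.* Pass to the freely falling frame. Flights become straight lines with constant velocities $p=v+gte_d$. Replace each parameter $v_*$ by the corresponding $p_*$, a change of variables with Jacobian one. The velocities $p$ then do not depend on the vertex times.

We say that a function of the parameters has an absolutely continuous law if preimages of null sets are null. For fixed $v$, each of $v_*,v',v_*'$ has such a law. Indeed, $v'-v$ and $v_*'-v$ are the projections of $v_*-v$ on $\omega$ and on $\omega^\perp$, and $d\ge2$. If $v$ also has such a law, so does any pair among the four velocities, by the symmetries of the collision map.

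Take two flights with no common vertex. Join them by a shortest chain of flights with velocities $p_0,\dots,p_r$, where $r\ge2$. Consecutive flights of the chain meet at distinct vertices, at times $s_1,\dots,s_r$. Apply the preceding observation starting from the part of the chain nearest the root. It shows that $(p_0,\dots,p_r)$ has an absolutely continuous law. In particular, $p_1-p_0$ and $p_r-p_0$ are linearly independent almost everywhere.

If the two end flights met at a time $t$, then
$$\sum_{i=1}^rs_i(p_i-p_{i-1})=t\,(p_r-p_0).$$
Projecting orthogonally to $p_r-p_0$ determines $s_1$ from the other parameters. So this happens only on a null set.

The parabola of each flight also has an absolutely continuous law, because the root position translates the whole tree. Hence, almost everywhere, legs reach $\partial\Omega$ transversally, at $C^1$ points, and at times other than $-T$ and $0$. Births occur at continuity points of $\widehat G$. We may also assume that the vertex times are distinct and that $b>0$ at each vertex.

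*Step 5: passage to the limit.* Fix a record that is valid in the limit and has these properties. Build it with diameter $\varepsilon$. The vertex times and the velocities $p$ are unchanged, positions move by $O(L\varepsilon)$, and the birth and exit points converge.

For small $\varepsilon$, flights with no common vertex stay more than $\varepsilon$ apart. Flights with a common vertex are in uniform relative motion, so they have no other encounter. The record therefore comes from a sequence $\Gamma$ with no recollision, whose incompatibility graph is $\tau$. The integrand (15) converges to the weight of the tree.

If a record is not valid in the limit, apply the same reasoning to its longest valid initial part. Almost everywhere, the time of the next vertex is at positive distance from the lifetime of its leg. So the record is also invalid for small $\varepsilon$.

Choose $L$ outside the countable set of values that the limiting size takes with positive measure. Dominated convergence gives convergence of the truncated densities in $L^1(dz)$. Finally let $L\to\infty$, using Step 1 and the absolute convergence of the tree series. ∎

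**End of the proof of Theorem 2.** With $\varphi=0$, Proposition 6 gives $f_1^{\varepsilon_j,T_j}\to f(T)$ in $L^1$ whenever $\varepsilon_j\to0$ and $T_j\to T$. By a diagonal argument, $T\mapsto f(T)$ is continuous on $[0,\infty]$. By compactness of $[0,\infty]$, the convergence is uniform. This is (3) for $k=1$. The second bound in (4) gives (3) for every $k$. ∎

## 7. Proof of Theorem 3

Take $T=\infty$, and put $\Lambda_\varepsilon(s)=\mu^{-1}\log E_\varepsilon e^{s\mu\pi}$. By (10) and (11), $\Lambda_\varepsilon$ is analytic and bounded by $C$ on $|s|<1$. Also $\Lambda_\varepsilon'(0)=E_\varepsilon\pi$.

Cauchy's estimates give $|\Lambda_\varepsilon(s)-s\Lambda_\varepsilon'(0)|\le C|s|^2$ for $|s|\le1/2$. The exponential Chebyshev inequality then gives the concentration bound. They also give, for fixed real $y$,
$$\log E_\varepsilon e^{iy\sqrt\mu(\pi-E_\varepsilon\pi)}=-\tfrac12y^2\Lambda_\varepsilon''(0)+O(\mu^{-1/2}).$$
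It remains to show that $\Lambda_\varepsilon''(0)\to V(\varphi)$.

Let $(F_s,B_s)$ solve (13) with $s\varphi$ in place of $\varphi$. The contraction iterates are analytic in $s$ and converge uniformly, so the solution is analytic in $s$. By Proposition 6,
$$\Lambda_\varepsilon'(s)=\int\varphi\,d\rho_{s\varphi}^{\varepsilon,\infty}\longrightarrow\int\varphi\,e^{s\varphi}F_s(0)\,dz.$$
Put $h=\partial_sF_s|_{s=0}$ and $\chi=\partial_sB_s|_{s=0}$. By Vitali's theorem,
$$\Lambda_\varepsilon''(0)\longrightarrow\int\varphi^2f\,dz+\int\varphi\,h(0)\,dz.\tag{16}$$

Cauchy's estimates give $|h|\le M$ and $|\chi|\le m$. Differentiating (13) at $(F,B)=(f,1)$ gives
$$(\partial_t+D)h=\mathcal Ah+\int_*(f'f_*'-ff_*)\chi_*,\qquad-(\partial_t+D)\chi=\mathcal A^*\chi,$$
where
$$\mathcal Ah=\int_*(h'f_*'+f'h_*'-hf_*-fh_*),\qquad\mathcal A^*\chi=\int_*f_*(\chi'+\chi_*'-\chi-\chi_*).$$
The data are $h=0$ on $\Sigma_-$, $\chi=0$ on $\Sigma_+$, and $\chi(0)=\varphi$.

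By (W2), (W3) and $m\ge1$, we have $|\mathcal A^*\chi(t)|\le\frac12wm\,\|\chi(t)/m\|_\infty$. By (14), the mild equation for $\chi$ is a contraction in the norm $\sup|\chi|/m$, which proves uniqueness. It is also a contraction in the norm $\sup|\chi|/(e^tm)$, because
$$(\partial_t+D)(e^tm)\le-3w\,e^tm.$$
Hence $|\chi(t)|\le Ce^tm$ for $t\le0$.

Now integrate $(\partial_t+D)(h\chi)$ over $(-\infty,0)\times\Omega\times\mathbb R^d$. All terms are absolutely integrable by (W2), (W3) and this decay. The boundary terms vanish, since $h\chi=0$ on $\Sigma_-\cup\Sigma_+$. The usual collisional changes of variables give $\int\chi\,\mathcal Ah\,dz=\int h\,\mathcal A^*\chi\,dz$. Therefore
$$\int\varphi\,h(0)\,dz=\int_{-\infty}^0dt\int dz\int_*(f'f_*'-ff_*)\,\chi\chi_*.$$
Together with (16), this proves the theorem. ∎
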